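# Fundamental groups of reduced group C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a class of groups $G$ containing a suitable sequence of commuting elements of prime order $p$, a projection $e$ of trace $1/p$ is constructed in the group algebra, together with a $*$-isomorphism $\mathbb C[G]\cong e\,\mathbb C[G]\,e$. The isomorphism scales the canonical trace and so extends to the reduced C\*-algebra. It follows that a simple reduced group C\*-algebra can have nontrivial fundamental group. For a finitely presented point stabilizer in Thompson's group $V$, the fundamental group is $\mathbb Q_{>0}$. Further, every subgroup of $\mathbb Q_{>0}$ generated by primes is the fundamental group of the reduced C\*-algebra of a finitely generated C\*-simple group.

## §1. INTRODUCTION

For a unital simple C\*-algebra $A$ with a unique tracial state $\tau$, the fundamental group of Nawata and Watatani [16] is the subgroup
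$$
\mathcal F(A)=\{(\tau\otimes \mathrm{Tr})(q):\ q\in M_n(A)\text{ a projection},\ n\ge1,\ qM_n(A)q\cong A\}
$$
of $\mathbb R_{>0}$. It is the C\*-analogue of the invariant that Murray and von Neumann attached to a II$_1$ factor. A basic source of such algebras is the class of C\*-simple groups, those for which $C^*_r(G)$ is simple. The canonical trace is then the only tracial state [1]. The problem we consider is whether $\mathcal F(C^*_r(G))$ can be nontrivial. We show that it can, even for a finitely presented group.

The construction uses the following configuration. Let $G=N\rtimes\langle t\rangle$, with $t$ of infinite order, and let $p$ be a prime. A *$p$-chain* in $G$ consists of subgroups $N_0\subset N_1\subset\cdots$ with union $N$, and elements $c_n\in N_{n+1}\setminus N_n$ of order $p$, such that for every $n\ge0$:

1. $tN_nt^{-1}=N_{n+2}$ and $tc_nt^{-1}=c_{n+2}$;
2. $c_n$ commutes with $N_n$;
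3. any two subgroups of order $p$ in $\langle c_n,c_{n+1}\rangle$ are conjugate by an element of $N_{n+2}$ that commutes with $N_n$.

Since $c_{n+1}$ commutes with $N_{n+1}$ and lies outside it, $\langle c_n,c_{n+1}\rangle\cong(\mathbb Z/p)^2$.

**Theorem 1.1.** *Suppose that $G=N\rtimes\langle t\rangle$ has a $p$-chain, and put $e=\frac1p(1+c_0+\dots+c_0^{p-1})$. Then there is a $*$-isomorphism $\Theta:\mathbb C[G]\to e\,\mathbb C[G]\,e$ such that:*

*(a) $\tau(\Theta(x))=\tau(x)/p$ for all $x$;*

*(b) $\Theta(\mathbb C[N])=e\,\mathbb C[N]\,e$;*

*(c) $\Theta$ extends to isomorphisms $C^*_r(G)\cong eC^*_r(G)e$ and $C^*_r(N)\cong eC^*_r(N)e$.*

Earlier examples of nontrivial fundamental groups are of other kinds. They include UHF algebras and rotation algebras at quadratic irrationals (see [16], which builds on Kodaka [11]). Every countable subgroup of $\mathbb R_{>0}$ occurs for some separable algebra [17]. For the reduced C\*-algebras of nonabelian free groups the invariant is trivial [16]. The closest result is due to Suzuki [20], who constructs algebraic corner isomorphisms for *twisted* group algebras of Kazhdan groups. The cocycle is essential there, because it supplies the matrix units of the amplification. For untwisted groups, Chifan, Drimbe and Ioana [5] embed certain group factors into all of their own corners, without surjectivity. We know of no earlier group $G$ for which $\mathcal F(C^*_r(G))$ was shown to be nontrivial.

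For a set $S$ of primes, let $\langle S\rangle$ denote the subgroup of $\mathbb Q_{>0}$ that it generates. Theorem 1.1 leads to the following.

**Theorem 1.2.** *For every nonempty set $S$ of primes there is a finitely generated C\*-simple group $G$ with*
$$\mathcal F(C^*_r(G))=\langle S\rangle .$$
*When $S$ is the set of all primes, one can take for $G$ the stabilizer of the point $111\cdots$ in Thompson's group $V$, and this group is finitely presented.*

The inclusion $\supset$ comes from Theorem 1.1. The reverse inclusion uses Lück's theorem on the range of the trace [13] and known cases of the Baum–Connes conjecture. The same argument shows that no group satisfying that conjecture can have a fundamental group larger than $\mathbb Q_{>0}$. Simplicity is obtained from criteria of Le Boudec and Matte Bon [12] and of de la Harpe [8].

Although every integer belongs to $\mathbb Q_{>0}$, these isomorphisms do not come from matrix decompositions.

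**Corollary 1.3.** *Let $G$ be the above point stabilizer in $V$, and let $A=C_r^*(G)$. For every $n\ge2$ there is a projection $q\in\mathbb C[G]$ of trace $1/n$ with $qAq\cong A$. However, $A$ is not isomorphic to $M_n(D)$ for any C\*-algebra $D$.*

The idea of the proof is to find a projection $f$ that is inverse to $e$, in the sense that commuting copies of $e$ and $f$ have product equivalent to $1$. One then carries out the Eilenberg swindle $1=(ef)(ef)\cdots=e(fe)(fe)\cdots=e$ along the chain. The use of asymptotically central pieces to absorb an amplification goes back to McDuff [15]. The transport of a projection along a chain resembles the index of a quantum cellular automaton [7]. Neither theory is needed in the proofs.

The sections are arranged in this way:

- *Section 2*: the inverse of $e$ is written down.
- *Section 3*: it is used to build a partial isometry that moves $e$ two steps along the chain.
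- *Section 4*: the isomorphism $\Theta$ is defined, and Theorem 1.1 is proved.
- *Section 5*: the fundamental group is bounded from above.
- *Section 6*: the point stabilizer in $V$ is treated, giving Corollary 1.3 and the last assertion of Theorem 1.2.
- *Section 7*: the groups for arbitrary $S$ are constructed.

All groups are countable and discrete, and $\tau$ denotes the canonical trace. For a finite subgroup $K$ we write $P_K=|K|^{-1}\sum_{k\in K}k$, and we abbreviate $P_{\langle c\rangle}$ to $e_c$. An element of a group algebra multiplies a matrix over that algebra entry by entry.

## §2. AN INVERTIBLE PROJECTION

Let $L$ be a group. Two projections $q,q'$ in matrix algebras over $\mathbb C[L]$ are *equivalent* if $z^*z=q$ and $zz^*=q'$ for some rectangular matrix $z$ over $\mathbb C[L]$. The equivalence classes $[q]$ form a commutative monoid under direct sum, and $[q+q']=[q]+[q']$ when $qq'=0$. We do not assume that this monoid has cancellation.

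For an element $d\in L$ of order $p$, put
$$
f_d=\operatorname{diag}(1,\,1-e_d,\,\dots,\,1-e_d)\in M_{p+1}(\mathbb C[L]).
$$
This projection has unnormalized trace $1+p(1-1/p)=p$.

**Lemma 2.1.** *Let $c,d\in L$ generate a subgroup $K\cong(\mathbb Z/p)^2$, all of whose subgroups of order $p$ are conjugate in $L$. Then there is a column $w$ of length $p+1$ over $\mathbb C[L]$ with*
$$
w^*w=1,\qquad ww^*=e_cf_d .
$$

*Proof.* List the subgroups of order $p$ in $K$ as $\ell_0=\langle c\rangle,\ell_1,\dots,\ell_p$. Put $P=P_K$ and $X_j=P_{\ell_j}-P$. Each nontrivial character of $K$ has exactly one $\ell_j$ as its kernel. Therefore $P,X_0,\dots,X_p$ are mutually orthogonal projections with sum $1$.

Since $e_c=P+X_0$ and $e_c(1-e_d)=X_0$, we have
$$
[e_cf_d]=[P]+(p+1)[X_0].
$$
Since $\ell_0$ and $\ell_j$ are conjugate in $L$, the projections $P_{\ell_0}$ and $P_{\ell_j}$ are equivalent. That is,
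$$
[P]+[X_0]=[P]+[X_j],\qquad j=1,\dots,p. \tag{2.1}
$$
The summand $[P]$ is still present after each use of (2.1). We may therefore apply (2.1) for $j=1,\dots,p$ in turn, each time replacing one copy of $[X_0]$ by $[X_j]$. The result is
$$
[e_cf_d]=[P]+[X_0]+[X_1]+\dots+[X_p]=[1]. \qquad\square
$$

## §3. MOVING THE PROJECTION

Fix a $p$-chain in $G=N\rtimes\langle t\rangle$. Throughout this section and the next, write
$$
e=e_{c_0},\qquad e'=e_{c_2}=tet^{-1},\qquad f=f_{c_1}.
$$
Then $e$ lies in $\mathbb C[N_1]$ and commutes with $N_0$. The entries of $f$ lie in $\mathbb C[N_2]$ and commute with $N_1$. The projection $e'$ commutes with $N_2$.

**Proposition 3.1.** *There is an element $v\in\mathbb C[N_3]$ such that:*

*(i) $v$ commutes with $N_0$;*

*(ii) $v^*v=e$ and $vv^*=e'$;*

*(iii) $v\,\mathbb C[N_1]\,v^*\subset\mathbb C[N_2]\,e'$.*

*Proof.* Let $L_n$ be the centralizer of $N_n$ in $N_{n+2}$. It contains $c_n$ and $c_{n+1}$. By condition 3, Lemma 2.1 applies to the pair $(c_0,c_1)$ in $L_0$ and to the pair $(c_2,c_1)$ in $L_1$. We obtain a column $w_0$ over $\mathbb C[L_0]$ and a column $w_1$ over $\mathbb C[L_1]$ with
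$$
w_0^*w_0=w_1^*w_1=1,\qquad w_0w_0^*=ef,\qquad w_1w_1^*=e'f .
$$
In particular, $fw_0=w_0$ and $fw_1=w_1$. Define
$$
v=w_0^*w_1 .
$$
Both $L_0$ and $L_1$ lie in $N_3$ and commute with $N_0$. Hence $v\in\mathbb C[N_3]$, and (i) holds.

The entries of $w_1$ commute with $\mathbb C[N_1]$, which contains $e$. The entries of $w_0$ lie in $\mathbb C[N_2]$, so they commute with $e'$. Therefore
$$
v^*v=w_1^*\,ef\,w_1=e\,w_1^*w_1=e,\qquad vv^*=w_0^*\,e'f\,w_0=e'\,w_0^*w_0=e',
$$
which is (ii). For $y\in\mathbb C[N_1]$, the same commutation relations give
$$
vyv^*=w_0^*\,y\,w_1w_1^*\,w_0=w_0^*\,ye'f\,w_0=(w_0^*\,yf\,w_0)\,e' .
$$
The element in parentheses belongs to $\mathbb C[N_2]$, which proves (iii). $\square$

Property (iii) is the one that will make $\Theta$ surjective. It says that after $e$ has been moved to $e'$, the transported algebra no longer interacts with the new projection.

## §4. THE CORNER ISOMORPHISM

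Put
$$
T=v^*t .
$$
Then $TT^*=v^*v=e$ and $T^*T=t^{-1}e't=e$. Thus $T$ is a unitary of the corner $e\,\mathbb C[G]\,e$, and its powers below are taken in that corner. Note that $T^m\in\mathbb C[N]\,t^m$ for every $m\in\mathbb Z$.

We have $t^{-1}N_0t\subset t^{-1}N_2t=N_0$. For $x\in\mathbb C[N_0]$, parts (i) and (ii) of Proposition 3.1 give
$$
T^{-1}(xe)T=t^{-1}\,vxev^*\,t=t^{-1}\,xe'\,t=(t^{-1}xt)\,e. \tag{4.1}
$$

*Proof of Theorem 1.1.*

**Definition of $\Theta$.** For $k\ge0$ and $x\in\mathbb C[N_{2k}]$, set
$$
\Theta(x)=T^k\,(t^{-k}xt^k)\,e\,T^{-k}. \tag{4.2}
$$
Here $t^{-k}xt^k\in\mathbb C[N_0]$, and $e$ commutes with $N_0$. So (4.2) is a unital $*$-homomorphism from $\mathbb C[N_{2k}]$ into $e\,\mathbb C[N]\,e$. By (4.1), the right side is unchanged when $k$ is replaced by $k+1$. Hence $\Theta$ is well defined on $\mathbb C[N]$.

Formula (4.2) also shows that $\Theta(txt^{-1})=T\,\Theta(x)\,T^{-1}$. Consequently
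$$
\Theta(xt^m)=\Theta(x)\,T^m,\qquad x\in\mathbb C[N],\ m\in\mathbb Z,
$$
defines a unital $*$-homomorphism $\mathbb C[G]\to e\,\mathbb C[G]\,e$.

**The trace.** Since $c_0$ has prime order and lies outside $N_0$, we have $\langle c_0\rangle\cap N_0=1$. Thus $\tau(x'e)=\tau(x')/p$ for $x'\in\mathbb C[N_0]$. By (4.2) and the trace property, (a) holds on $\mathbb C[N]$. For $m\ne0$, both $xt^m$ and its image lie in $\mathbb C[N]\,t^m$, so both have trace zero. This proves (a). As $\tau$ is faithful, $\Theta$ is injective.

**Surjectivity.** For $k\ge0$, let $D_k=e\,\mathbb C[N_{2k+1}]\,e$. By Proposition 3.1(iii),
$$
T^{-1}D_0T=t^{-1}\,vD_0v^*\,t\ \subset\ t^{-1}\,\mathbb C[N_2]\,e'\,t=\mathbb C[N_0]\,e=\Theta(\mathbb C[N_0]).
$$
For $k\ge1$ we have $v\in\mathbb C[N_3]\subset\mathbb C[N_{2k+1}]$, and so
$$
T^{-1}D_kT\ \subset\ t^{-1}\,e'\,\mathbb C[N_{2k+1}]\,e'\,t=D_{k-1}.
$$
The algebra $\Theta(\mathbb C[N])$ is invariant under conjugation by $T$. By induction it contains every $D_k$, and hence it equals $e\,\mathbb C[N]\,e$. This proves (b).

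The corner $e\,\mathbb C[G]\,e$ is spanned by elements $z=e\,xt^m\,e$ with $x\in\mathbb C[N]$. For such an element, $zT^{-m}\in e\,\mathbb C[N]\,e$, so $z$ lies in the range of $\Theta$. Thus $\Theta$ is onto.

**Continuity.** Since $\tau$ is faithful on $C^*_r(G)$, the norm of that algebra is given by
$$
\|x\|=\lim_{k\to\infty}\tau\big((x^*x)^k\big)^{1/2k}.
$$
By (a), it follows that $\|\Theta(x)\|=\|x\|$. Passing to closures gives (c). $\square$

*Remark.* The columns of Lemma 2.1 are built from group elements and the projections $P$ and $X_j$, so their coefficients lie in $\mathbb Z[1/p]$. The same proof therefore gives $\mathbb Z[1/p][G]\cong e\,\mathbb Z[1/p][G]\,e$.

## §5. THE UPPER BOUND

Lück's theorem [13] states the following. On the image of the Baum–Connes assembly map in $K_0(C^*_r(G))$, the canonical trace takes values in the subring of $\mathbb Q$ generated by the reciprocals of the orders of the finite subgroups of $G$.

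**Proposition 5.1.** *Let $G$ be a C\*-simple group whose assembly map is surjective. Suppose that every prime dividing the order of a finite subgroup of $G$ belongs to $S$. Then $\mathcal F(C^*_r(G))\subset\langle S\rangle$.*

*Proof.* Let $\lambda\in\mathcal F(C^*_r(G))$. The fundamental group is a group, so both $\lambda$ and $\lambda^{-1}$ are traces of projections in matrix algebras over $C^*_r(G)$. By Lück's theorem, both belong to $\mathbb Z[1/p:p\in S]$. The positive units of this ring form the group $\langle S\rangle$. $\square$

We write BC for the Baum–Connes conjecture with coefficients, and use these results:

- **(B1)** Groups with the Haagerup property satisfy BC [9] and are K-amenable [21].
- **(B2)** BC passes to subgroups [3].
- **(B3)** A group acting on a tree without inversions satisfies BC if its vertex stabilizers do [18].
- **(B4)** An extension with torsion-free quotient satisfies BC if the kernel and the quotient do [19].

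## §6. A POINT STABILIZER IN THOMPSON'S GROUP

Thompson's group $V$ consists of the homeomorphisms of $\{0,1\}^{\mathbb N}$ that are locally given by prefix replacements $\alpha\omega\mapsto\beta\omega$. It is simple and finitely presented [2], contains a nonabelian free group, and has the Haagerup property [6]. We write $[\alpha]$ for the cylinder with prefix $\alpha$.

A nonempty clopen set is a disjoint union of $m$ cylinders for every large $m$. Hence any two nonempty clopen sets are related by a homeomorphism that is locally a prefix replacement. We call such a homeomorphism *admissible*. In particular, the elements of $V$ supported in a given nonempty clopen set form a copy of $V$.

Let $G$ be the stabilizer of $\xi=111\cdots$ in $V$, and let $N$ be the subgroup of elements that are the identity near $\xi$.

**Theorem 6.1.** *The group $G$ is finitely presented, and $N$ is simple. Both groups are C\*-simple, and*
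$$
\mathcal F(C^*_r(G))=\mathcal F(C^*_r(N))=\mathbb Q_{>0}.
$$

*Proof.* Near $\xi$, an element of $G$ has the form $1^a\omega\mapsto1^b\omega$. The integer $b-a$ defines a homomorphism $G\to\mathbb Z$ with kernel $N$. It takes the value $1$ on the element
$$
t:\quad 00\omega\mapsto0\omega,\qquad 01\omega\mapsto10\omega,\qquad 1\omega\mapsto11\omega .
$$
Thus $G=N\rtimes\langle t\rangle$. Define
$$
Y_0=[0],\qquad Y_1=[0]\cup[100],\qquad Y_{n+2}=t(Y_n).
$$
These clopen sets are strictly increasing, and $Y_{2k}$ is the complement of $[1^{k+1}]$. Let $N_n$ be the group of elements of $V$ supported in $Y_n$. Then $N=\bigcup_nN_n$ and $tN_nt^{-1}=N_{n+2}$.

Each $N_n$ is isomorphic to $V$, so $N$ is simple. The group $G$ is the ascending HNN extension of $N_0\cong V$ along $x\mapsto t^{-1}xt$, so it is finitely presented.

Fix a prime $p$, and put $Z_n=Y_{n+1}\setminus Y_n$. For $n=0,1$, choose $p+1$ disjoint cylinders in $Z_n$. Let $c_n$ permute $p$ of them cyclically by prefix replacements and fix all other points. Define the remaining $c_n$ by $c_{n+2}=tc_nt^{-1}$. Then $c_n$ has order $p$ and is supported in $Z_n$. Hence $c_n\in N_{n+1}\setminus N_n$, and conditions 1 and 2 hold.

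To check condition 3, put $Z=Z_n\cup Z_{n+1}$. Every nontrivial $g\in\langle c_n,c_{n+1}\rangle$ has support of the form
$$
U\sqcup gU\sqcup\dots\sqcup g^{p-1}U\ \subsetneq\ Z,
$$
with $U$ nonempty and clopen. Let $g'$ be another such element, with corresponding set $U'$. We build a conjugating element $h$ in three pieces.

- Choose an admissible $h:U\to U'$, and extend it to the support of $g$ by $h(g^iy)=g'^{\,i}h(y)$.
- The complements of the two supports in $Z$ are nonempty and clopen. Let $h$ be any admissible map between them.
- Off $Z$, let $h$ be the identity.

Then $hgh^{-1}=g'$. Since $h$ is supported in $Y_{n+2}\setminus Y_n$, it belongs to $N_{n+2}$ and commutes with $N_n$. Thus $G$ has a $p$-chain for every prime $p$.

By Le Boudec and Matte Bon [12], a countable group of homeomorphisms of a Hausdorff space is C\*-simple if, for every nonempty open set, the subgroup of elements supported in that set is nonamenable. For both $G$ and $N$, each such subgroup contains a copy of $V$. So both groups are C\*-simple.

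Theorem 1.1 now shows that $1/p$ belongs to both fundamental groups for every prime $p$. Both groups have the Haagerup property, being subgroups of $V$. By (B1) and Proposition 5.1, both fundamental groups are contained in $\mathbb Q_{>0}$. $\square$

*Proof of Corollary 1.3.* Write $n$ as a product of primes, and compose the corresponding maps of Theorem 1.1. The composite carries $A$ onto $qAq$, where $q\in\mathbb C[G]$ is the image of $1$ and has trace $1/n$.

By (B1), the quotient map $C^*(G)\to A$ induces an isomorphism on $K_0$. The trivial representation therefore gives a homomorphism $K_0(A)\to\mathbb Z$ that sends $[1]$ to $1$. If $A\cong M_n(D)$, then $[1]$ is divisible by $n$ in $K_0(A)$, which is impossible. $\square$

## §7. PRESCRIBING THE PRIMES

Fix a nonempty set $S$ of primes. We first build a group with a $p$-chain for each $p\in S$ and no other primes in its torsion. One amalgamation then makes it finitely generated and C\*-simple.

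Let $C=\bigoplus_{p\in S}\mathbb Z/p$. Choose an automorphism $u$ of $C\oplus C$ that, for each $p\in S$, permutes the $p+1$ subgroups of order $p$ transitively. For example, identify the $p$-component with $\mathbb F_{p^2}$ and multiply by a generator of $\mathbb F_{p^2}^\times$. Let $C_n$, $n\in\mathbb Z$, be copies of $C$, and put
$$
W=\bigoplus_{n\in\mathbb Z}C_n,\qquad R=\big\langle u_n\ (n\in\mathbb Z)\ \big|\ u_mu_n=u_nu_m \text{ for } |m-n|\ge2\big\rangle .
$$
The right-angled Artin group $R$ acts on $W$: the generator $u_n$ acts as $u$ on $C_n\oplus C_{n+1}$ and trivially on the other summands. Let $t$ act on $W\rtimes R$ by adding $2$ to all indices, and set
$$
G_0=(W\rtimes R)\rtimes\langle t\rangle .
$$
For $m\in\mathbb Z$, let $B_m$ be the subgroup generated by all $C_k$ and $u_k$ with $k\ge m$. Then $C_0$ commutes with $B_1$ and meets it trivially. Put $E=C_0\times B_1$.

By the Higman–Neumann–Neumann construction [14, Theorem IV.3.1], $C$ embeds in a two-generator group $H$ that is an HNN extension of the free product of $C$ with a free group of rank two. Identify $C\subset H$ with $C_0$, and define
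$$
G=G_0*_E(H\times B_1).
$$

**Lemma 7.1.** *The group $G$ is finitely generated and has a $p$-chain for every $p\in S$.*

*Proof.* For each $p\in S$, some power of $u_0$ carries the $p$-component of $C_0$ onto that of $C_1$. Hence $H$, $u_0$, $u_1$ and $t$ generate $G$.

There is a homomorphism $G\to\mathbb Z$ that sends $t$ to $1$ and kills $W$, $R$ and $H$. Its kernel $N$ is generated by $W$, $R$ and the subgroups $H_j=t^jHt^{-j}$, $j\in\mathbb Z$. For $n\ge0$, put
$$
N_n=\big\langle\, C_k\ (k<n),\ \ u_k\ (k\le n-2),\ \ H_j\ (2j<n)\,\big\rangle .
$$
These subgroups increase to $N$, and $tN_nt^{-1}=N_{n+2}$.

The group $H_j$ commutes with $B_{2j+1}$, which contains $C_n$ and $u_n$ whenever $2j<n$. Together with the defining relations of $W\rtimes R$, this shows that $C_n$ and $u_n$ commute with $N_n$.

Fix an element of order $p$ in $C$, and let $c_n$ be its copy in $C_n$. Then $c_n\in N_{n+1}$, and conditions 1 and 2 hold. The element $u_n\in N_{n+2}$ permutes the subgroups of order $p$ in $\langle c_n,c_{n+1}\rangle$ transitively, which gives condition 3. Finally $c_n\notin N_n$, because $u_n$ commutes with $N_n$ but not with $c_n$. $\square$

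**Lemma 7.2.** *The group $G$ is C\*-simple.*

*Proof.* We use de la Harpe's criterion ([8, Proposition 10]; see also [10]). It applies to an amalgam over $E$ in which $E$ has index at least $3$ in one factor and at least $2$ in the other. Suppose that for every finite set $X$ of nontrivial elements there is a $g$ with $gXg^{-1}\cap E=\emptyset$. Then the reduced C\*-algebra of the amalgam is simple and has a unique tracial state.

In our case both indices are infinite. The subgroups $B_m$ decrease to the trivial group. Indeed, any element of $R$ involves only generators $u_k$ with $k<m$, for some $m$. The retraction of $R$ that kills all $u_k$ with $k\ge m$ then fixes this element and annihilates the image of $B_m$ in $R$. Hence $\bigcap_mB_m$ lies in $\bigcap_m\bigoplus_{k\ge m}C_k$, which is trivial.

Since $t^kEt^{-k}\subset B_{2k}$, a finite set $X$ of nontrivial elements is disjoint from $t^kEt^{-k}$ for large $k$. So $g=t^{-k}$ has the required property. $\square$

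**Lemma 7.3.** *The group $G$ satisfies BC, and every prime dividing the order of a finite subgroup of $G$ belongs to $S$.*

*Proof.* Finitely generated right-angled Artin groups are torsion-free and act properly on CAT(0) cube complexes. They therefore have the Haagerup property, which passes to countable increasing unions [4]. So $R$ is torsion-free and has the Haagerup property. Applying (B1) to $W$, $R$ and $\mathbb Z$, and then (B4) twice, we see that $G_0$ satisfies BC. Since $G_0/W$ is torsion-free, every finite subgroup of $G_0$ lies in $W$. Thus $G_0$ and its subgroups have both asserted properties, by (B2).

Both properties pass from the vertex stabilizers to any group acting on a tree without inversions. For BC this is (B3). For finite subgroups it holds because each of them fixes a vertex.

The group $H$ is obtained from $C$ by finitely many HNN extensions. Hence $H\times B_1$ is obtained by finitely many HNN extensions from $C\times B_1\cong E\subset G_0$, and so it has both properties. The action of $G$ on the Bass–Serre tree of the amalgam completes the proof. $\square$

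*Proof of Theorem 1.2.* By Lemmas 7.1 and 7.2, $G$ is finitely generated and C\*-simple. By Lemma 7.1 and Theorem 1.1, $1/p\in\mathcal F(C^*_r(G))$ for every $p\in S$. Lemma 7.3 and Proposition 5.1 give $\mathcal F(C^*_r(G))\subset\langle S\rangle$. Hence equality holds. The last assertion of the theorem is contained in Theorem 6.1. $\square$

*Remark.* We do not know whether a subgroup of $\mathbb Q_{>0}$ that is not generated by primes, such as $6^{\mathbb Z}$, can occur. We also do not know the fundamental group of $C^*_r(V)$ itself. A group with a $p$-chain maps onto $\mathbb Z$, so the method does not apply to Kazhdan groups. In particular, it does not decide whether an untwisted group factor with property (T) can have nontrivial fundamental group.
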